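\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\Z{\mathbb Z}\def\C{\mathbb C}\def\N{\mathbb N}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\HH{\mathbb H}\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cF{\mathcal F}
\def\bV{\mathbf V}\def\cc{\mathsf c}\def\ee{\mathsf e}\def\irrn{\mathsf a}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\rk}{rk}
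\DeclareMathOperator{\ct}{ct}\DeclareMathOperator{\slp}{sl}\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\wt}{wt}

\title[$E$-polynomials of tame and wild character varieties]{An isomorphism theorem and the $E$-polynomials of tame and wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Character variety, Stokes data, Yokonuma--Hecke algebra, $E$-polynomial}
\subjclass[2020]{14M35, 20C08, 34M40, 14G15}

\begin{document}

\begin{abstract}
In this paper, we compute the $E$-polynomial of every $\GL_n$-character variety of a compact Riemann surface with prescribed singularities. The irregular types may be ramified, the formal monodromies may have any Jordan form, and no genericity is assumed. We first count Stokes local systems over finite fields, using an isomorphism with matrix algebras over tensor products of Iwahori--Hecke algebras. We then prove an inversion theorem, which extracts the number of irreducible objects from this count. The same method gives the $E$-polynomial of the $\SL_n$-character variety of a closed surface for all $n$.
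\end{abstract}

\maketitle

\section{Introduction}

The $E$-polynomial of a complex variety is the Euler characteristic of its compactly supported cohomology, refined by the mixed Hodge structure. Hausel and Rodriguez-Villegas \cite{HR} computed it for the twisted character varieties of a closed surface by counting points over finite fields. Their method was extended to punctured surfaces in \cite{HLR,Le}, and to $\SL_n$ in \cite{Me}. All these results rest on two hypotheses. The local monodromies are \emph{generic}, so that every representation is irreducible, and the singularities are \emph{tame}.

Without the first hypothesis, the points of the variety are the semisimple representations, whereas character theory counts all representations. The basic example is the character variety $\Hom(\pi_1(X),\GL_n)/\!/\GL_n$ of a closed surface $X$, together with its analogue for $\SL_n$. The case $n=2$ was treated in \cite{LMN,MM}, and Baraglia and Hekmati \cite{BH} reached $n=3$. In general, the problem reduces to the irreducible locus \cite{FNZ}; see \cite{Za} for a recent survey. We know of no formula for $n\geq4$ in genus at least $2$. The corresponding problem for free groups was solved by Mozgovoy and Reineke \cite{MR}. For surfaces, the available general results concern other invariants: the point count of the character stack \cite{Sc}, the intersection cohomology \cite{DHS}, and irreducibility \cite{Sh}.

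Without the second hypothesis, one obtains the wild character varieties of Boalch and Yamakawa \cite{Bo,BY}. Hausel, Mereb and Wong \cite{HMW} computed their $E$-polynomials in the generic case when the irregular types are unramified with regular semisimple leading term. They used the characters of the Yokonuma--Hecke algebra. Further counts for exponents of multiplicity one appear in \cite{STZ,SXY,KW}. For higher multiplicities, formulas have been conjectured for certain unramified families in \cite{DDP,Di}, and for a ramified family in \cite{CDDNP}.

We remove both hypotheses. Our starting point is the isomorphism between the Yokonuma--Hecke algebra and a direct sum of matrix algebras over tensor products of Iwahori--Hecke algebras. It is due to Lusztig \cite{Lu} and Jacon and Poulain d'Andecy \cite{JP}. Chlouveraki and Pouchin \cite{CP} used it to determine the structure of the Framisation of the Temperley--Lieb algebra. Their idea is to colour the strands by idempotents, and to follow a given element through the isomorphism, where it breaks up into pieces of one colour each. We apply this to the braid of an irregular singularity, with the cuspidal representations of the groups $\GL_m(\F_q)$ as colours.

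In the first part of the paper, we put the isomorphism in the form that we need (Theorem \ref{iso}), and compute the traces of the pieces of one colour (Proposition \ref{trace}). This gives a product formula for the number of Stokes local systems with flags, for arbitrary genus and arbitrary irregular types (Theorem \ref{count}).

In the second part, we prove an inversion theorem, valid in any category whose extension groups behave like those of local systems on a closed surface (Theorem \ref{inversion}). It expresses the weighted number of all objects through the number of simple ones. The main result is Theorem \ref{main}: every character variety, tame or wild, has polynomial count, and its $E$-polynomial is given by an explicit triangular system of equations. In the generic case we obtain a closed formula and the ``curious Poincar\'e duality'' (Corollary \ref{generic}).

Finally, we turn to closed surfaces. We compute the $E$-polynomials for $\GL_n$ and $\SL_n$ in every rank (Theorem \ref{closed}), and the Euler characteristics for $\PGL_n$ (Corollary \ref{euler}).

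Our results concern the $E$-polynomial only. We do not address the conjectures on mixed Hodge polynomials in \cite{HMW,DDP,Di,CDDNP}, and we have not compared our normalisations with those of the last three papers.

\section{Representation theory of the general linear group over a finite field}

This section collects classical material, and ends with the isomorphism theorem.

\subsection{Partitions and generating series}
We write $v=q^{1/2}$. For a partition $\lambda$, let $\ct(\lambda)$ be the sum over its nodes of the column index minus the row index, and set
$$H_\lambda(q):=v^{\ct(\lambda)}\prod_h(v^h-v^{-h}),$$
where $h$ runs over the hook lengths of $\lambda$. We denote by $s_\lambda$ the Schur functions, by $\langle\,,\rangle$ the Hall inner product, and by $p_r[f]$ the plethysm with a power sum. The plethysm acts on the variables of $f$ and \emph{not} on $q$. For $\sigma\in\Q$, let $\tau^\sigma$ be the linear operator $s_\lambda\mapsto q^{\sigma\ct(\lambda)}s_\lambda$.

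For a series without constant term, we set
$$\Exp\Big(\sum_xf_x(q)T^x\Big):=\exp\Big(\sum_{N\geq1}\frac1N\sum_xf_x(q^N)T^{Nx}\Big),$$
and $\Log$ is the inverse of $\Exp$. We write $[T^x]$ for the coefficient of $T^x$, and $(q)_m:=\prod_{i=1}^m(1-q^i)$. Euler's identity reads $\sum_mT^m/(q)_m=\Exp(T/(1-q))$.

\subsection{The Iwahori--Hecke algebra $\cH_m(q)$}
This is the quotient of the group algebra of the braid group on $m$ strands by the relations $G_i^2=1+(v-v^{-1})G_i$. The image of a braid $b$ is denoted by $G_b$. For real $v>0$, the algebra is split semisimple \cite{GP}. Its simple modules $S^\lambda$ are labelled by the partitions of $m$, with $G_i=v$ on $S^{(m)}$. The full twist acts on $S^\lambda$ as $q^{\ct(\lambda)}$. We fix a primitive idempotent $\ee_\lambda$ belonging to $S^\lambda$. In seminormal form, these modules and idempotents are given by rational functions of $v$ with no poles for $v>0$.

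\subsection{Parabolic induction and its braiding}
Let $q$ be a prime power. We regard a complex representation $U$ of $\GL_m(\F_q)$ as a functor on the groupoid of $m$-dimensional $\F_q$-spaces. If $U'$ is a representation of $\GL_{m'}(\F_q)$, parabolic induction is given by
$$(U\circ U')(V)=\bigoplus_{W\subseteq V,\ \dim W=m}U(W)\otimes U'(V/W).$$
Any complement $W'$ of $W$ identifies $U(W)\otimes U'(V/W)$ with $U'(W')\otimes U(V/W')$. Summing over all complements gives a map $\cc:U\circ U'\to U'\circ U$. We set $\tilde\cc:=q^{-mm'/2}\cc$. The central character of an irreducible representation $\psi$ is denoted by $\omega_\psi$. If $\gamma$ is an irreducible cuspidal representation of $\GL_e(\F_q)$, we write $|\gamma|=e$. The following facts are due to Green \cite{Gr}, Howlett and Lehrer \cite{HL}, and Joyal and Street \cite{JS}.

\begin{thm}\label{classical}
\begin{enumerate}
\item[(a)] The maps $\cc$, and so the maps $\tilde\cc$, form a braiding for $\circ$.
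\item[(b)] The cuspidals with $|\gamma|=e$ correspond to the Frobenius orbits of size $e$ of characters $\theta$ of $\F_{q^e}^\times$, and $\omega_\gamma$ is the restriction of $\theta$ to $\F_q^\times$.
\item[(c)] For distinct cuspidals $\gamma,\gamma'$, we have $\tilde\cc^{\,2}=1$ on $\gamma\circ\gamma'$.
\item[(d)] Let $U$ be the product, in a fixed order, of the powers $\gamma^{\circ m_\gamma}$. The operators $\omega_\gamma(-1)\tilde\cc$ on adjacent factors equal to $\gamma$ are the generators $G_i$ in an isomorphism $\End(U)\cong\bigotimes_\gamma\cH_{m_\gamma}(q^{|\gamma|})$.
\item[(e)] The images $\chi$ of the idempotents $\bigotimes_\gamma\ee_{\lambda_\gamma}$, for $\sum|\gamma||\lambda_\gamma|=n$, are the irreducible representations of $\GL_n(\F_q)$, each occurring once. We have
$$|\GL_n(\F_q)|/\chi(1)=q^{n^2/2}\prod_\gamma H_{\lambda_\gamma}(q^{|\gamma|}),\qquad \omega_\chi=\prod_\gamma\omega_\gamma^{|\lambda_\gamma|}.$$
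\end{enumerate}
\end{thm}

\begin{rem}
The sign in (d) matters for ramified singularities. The component of $\cc^2$ on $\gamma\circ\gamma$ between two complementary subspaces is $\sum_y\gamma(-y)\otimes\gamma(y^{-1})$. By Schur orthogonality, this is $\omega_\gamma(-1)|\GL_e(\F_q)|/\gamma(1)$ times the flip, where $e=|\gamma|$. Hence $\cc^2=q^{e^2}+\omega_\gamma(-1)q^{e(e-1)/2}(q^e-1)\cc$.
\end{rem}

\subsection{An isomorphism theorem for braids coloured by cuspidals}
Fix multiplicities $(m_\gamma)$ with sum $m$. Let $\Gamma$ be the set of sequences $\underline\gamma=(\gamma_1,\dots,\gamma_m)$ of cuspidals with these multiplicities, and set $U_{\underline\gamma}:=\gamma_1\circ\dots\circ\gamma_m$. A braid $b$ whose strands are coloured by $\underline\gamma$ defines a map $\tilde\cc_b:U_{\underline\gamma}\to U_{\underline\gamma'}$. Let $b_\gamma$ be the braid formed by the strands of colour $\gamma$, and let $\ell(b_\gamma)$ be its exponent sum.

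\begin{thm}\label{iso}
There is an isomorphism
$$\End\Big(\bigoplus_{\underline\gamma\in\Gamma}U_{\underline\gamma}\Big)\cong\Mat_\Gamma\Big(\bigotimes_\gamma\cH_{m_\gamma}(q^{|\gamma|})\Big)$$
which sends $\tilde\cc_b$ to the matrix whose only non-zero entry is $\bigotimes_\gamma\omega_\gamma(-1)^{\ell(b_\gamma)}G_{b_\gamma}$, in position $(\underline\gamma',\underline\gamma)$.
\end{thm}

\begin{proof}
Let $\pi$ be the shortest permutation taking the sorted sequence to $\underline\gamma$. Identify $U_{\underline\gamma}$ with the representation $U$ of Theorem \ref{classical}(d) by means of $\tilde\cc_\pi$, the operator of the positive lift of $\pi$. This gives the isomorphism. It is enough to check the formula for a single crossing $s_i$, with operator $\tilde\cc_i$. We use Deodhar's lemma \cite[Lemma 2.1.2]{GP}.

If $\gamma_i\neq\gamma_{i+1}$, then $s_i\pi$ is the shortest permutation for $\underline\gamma'$, and $\tilde\cc_i\tilde\cc_\pi=\tilde\cc_{s_i\pi}$. When the length drops, this uses Theorem \ref{classical}(c). So the entry is $1$. If $\gamma_i=\gamma_{i+1}=\gamma$, then $s_i\pi=\pi s_{i'}$ with lengths adding, where $s_{i'}$ exchanges the same two strands in the sorted sequence. Thus $\tilde\cc_i\tilde\cc_\pi=\tilde\cc_\pi\tilde\cc_{i'}$, and the entry is $\omega_\gamma(-1)G_{i'}$.
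\end{proof}

\begin{rem}
For colours with $|\gamma|=1$, this is the theorem of \cite{Lu,JP,CP} for the Yokonuma--Hecke algebra, and we have followed the argument of \cite{JP,CP}. The other colours are needed as soon as an eigenvalue of a formal monodromy is repeated.
\end{rem}

\section{A counting formula for Stokes local systems}

Here we define the varieties to be studied, and count Stokes local systems with flags over $\F_q$.

\subsection{The wild character variety $\cM(\bV)$}
Let $X$ be a compact Riemann surface of genus $g$, and let $D$ be a set of $k\geq1$ points. Let $\widehat X$ be the real oriented blow-up along $D$, with boundary circles $\partial_a$ for $a\in D$. Choose a local coordinate $z$ at $a$. An \emph{exponent} is a polynomial $\phi$ in $z^{-1/N}$ without constant term, for some $N$. Its degree in $z^{-1}$ is denoted by $\slp(\phi)$, with $\slp(0)=0$.

For each $a$, we fix a finite non-empty set $\Theta_a$ of exponents which is stable under monodromy. An orbit $I$ of size $r_I$ defines a connected $r_I$-fold covering of $\partial_a$, and is called a \emph{circle}. The growth of $|e^\phi|$ orders $\Theta_a$ totally, except in finitely many \emph{Stokes directions}.

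A \emph{Stokes local system} over a field $K$ is a local system $L$ on $\widehat X$ with a filtration indexed by $\Theta_a$ on each arc of $\partial_a$ between Stokes directions. The filtrations on the two sides of a Stokes direction must have a common splitting. The graded pieces then form a local system on each circle $I$. We denote by $L_I$ its fibre at a base point, and by $h_I$ its monodromy.

We use two standard facts; see \cite{Bo}, where these objects are called Stokes filtered local systems, and \cite[Chapters 2, 3 and 5]{Sa}.
\begin{itemize}
\item Over $\C$, Stokes local systems are equivalent to meromorphic connections on $X$ with poles in $D$ and exponents in the $\Theta_a$. The formal isomorphism class corresponds to the conjugacy classes of the $h_I$.
\item The filtrations have canonical splittings, and so a Stokes local system is described by its monodromy and Stokes matrices. This is a statement of linear algebra, and holds over any field. Thus Stokes local systems are the finite-dimensional modules over a finitely generated algebra defined over $\Z$. Morphisms are strict, and the functor $L\mapsto(L_I)_I$ is exact and faithful.
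\end{itemize}

A \emph{formal type} $\bV$ of rank $n$ consists of the sets $\Theta_a$ and of a conjugacy class $\mathcal C_I\subset\GL_{m_I}(\C)$ for each circle, where $m_I\geq1$ and $\sum_{I\subseteq\Theta_a}r_Im_I=n$ for all $a$. The \emph{character variety} $\cM(\bV)$ is the affine quotient, by change of basis, of the variety of Stokes matrices with $h_I$ in the closure $\overline{\mathcal C}_I$ for all $I$ (cf.\ \cite{BY}). Its points are the semisimple Stokes local systems satisfying this condition. The irreducible ones with $h_I\in\mathcal C_I$ form an open subset $\cM^{\rm irr}(\bV)$. The tame case is the case where every $\Theta_a$ is $\{0\}$.

\subsection{The lattice of a formal type}
Let $\xi_{I,1},\dots,\xi_{I,w_I}$ be the roots of the minimal polynomial of $\mathcal C_I$, listed with multiplicity and with equal roots consecutive. Let $J$ be the set of pairs $j=(I,t)$ with $1\leq t\leq w_I$. Let $J_a$ consist of those with $I\subseteq\Theta_a$, and set $r_j:=r_I$. We define
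$$\Lambda:=\Big\{x\in\Z^J\ \Big|\ \rk x:=\sum_{j\in J_a}r_jx_j\text{ is independent of }a\Big\},\qquad P:=\Lambda\cap\N^J.$$
The formal type gives an element $d\in P$, with all coordinates positive, determined by
\begin{equation}\label{ranks}
\textstyle\sum_{s>t}d_{I,s}=\operatorname{rank}\prod_{s\leq t}(h-\xi_{I,s})\qquad(h\in\mathcal C_I,\ 0\leq t\leq w_I).
\end{equation}
These ranks characterise $\mathcal C_I$. For $\phi\in I$, write $x_\phi:=\sum_tx_{I,t}$. We set
\begin{gather*}
\irr_a(x,y):=\sum_{\phi,\phi'\in\Theta_a}\slp(\phi-\phi')\,x_\phi y_{\phi'},\qquad
\xi^x:=\prod_{j\in J}\big((-1)^{r_j-1}\xi_j\big)^{x_j},\\
(x,y):=(2g-2+k)\rk x\rk y+\sum_{a}\irr_a(x,y)-\sum_jx_jy_j,\qquad Q(x):=\tfrac12(x,x).
\end{gather*}

\subsection{Traces of Stokes braids}
Let $x\in P$ and $a\in D$. Take $\rk x$ strands, grouped into a block of $x_j$ strands for each pair $(\phi,j)$ with $j=(I,t)\in J_a$ and $\phi\in I$. Order the blocks according to $\phi$, and then by decreasing $t$. At each Stokes direction, the blocks are permuted. The \emph{Stokes braid} $\beta_a(x)$ is the product, around $\partial_a$, of the positive lifts of these permutations.

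Two exponents $\phi,\phi'$ are exchanged $2N\slp(\phi-\phi')$ times in $N$ turns. So $\beta_a(x)$ has length $\irr_a(x,x)$. Its permutation has $x_j$ cycles of length $r_j$ for each $j$, whence
\begin{equation}\label{parity}
\textstyle\irr_a(x,x)\equiv\sum_{j\in J_a}(r_j-1)x_j\pmod 2.
\end{equation}
It follows that $Q$ takes integer values on $P$, and so on $\Lambda$.

A \emph{cluster} is a subset of $\Theta_a$ of the form $\{\phi'\mid\slp(\phi'-\phi)\leq\sigma\}$, with $\phi\in\Theta_a$ and $\sigma\geq0$. The clusters form a tree under inclusion, with root $\Theta_a$ and with the singletons as leaves. Away from the Stokes directions, every cluster is an interval of $\Theta_a$. For a cluster $C$, let $\sigma_C$ be the largest value of $\slp(\phi-\phi')$ on $C$, and let $r_C$ be the size of the orbit of $C$ under monodromy.

Given partitions $\vec\lambda=(\lambda^j)_{j\in J}$, we define symmetric functions by
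$$Y_{\{\phi\}}:=\prod_ts_{\lambda^{(I,t)}}\quad(\phi\in I),\qquad
Y_C:=\tau^{r_C\sigma_C}\prod_{C'}p_{r_{C'}/r_C}\big[\tau^{-r_{C'}\sigma_C}Y_{C'}\big].$$
Here $C'$ runs over the children of $C$, one from each orbit. We set $Y_a(\vec\lambda):=Y_{\Theta_a}$.

\begin{prop}\label{trace}
Let $x_j=|\lambda^j|$ and $\beta=\beta_a(x)$. Let $\ee$ be the product of the idempotents $\ee_{\lambda^j}$, one on each block $(\phi,j)$. Then
$$\Tr(\ee\,G_\beta,S^\lambda)=\langle Y_a(\vec\lambda),s_\lambda\rangle.$$
\end{prop}

\begin{proof}
We adapt the computation of Rosso and Jones \cite{RJ} for torus knots. Let $N$ be a common denominator for the exponents, and let $\Delta_C^2$ be the full twist on the strands of $C$.

The braid $\beta$ is traced by the points $\phi(z)\in\C$, each replaced by $x_\phi$ nearby points, as $z$ runs around a small circle. Indeed, the crossings occur when two real parts agree, and they all have the same sign. The children of $C$ lie in small discs whose relative positions are distinct multiples of $z^{-\sigma_C}$. In $N$ turns, these discs revolve $N\sigma_C$ times about one another without spinning. Therefore
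\begin{equation}\label{twists}
\beta^N=\prod_C\Big(\Delta_C^2\prod_{C'\text{ child of }C}\Delta_{C'}^{-2}\Big)^{N\sigma_C}.
\end{equation}

The central idempotents of the parabolic subalgebras attached to the clusters commute with each other and with $\ee$. They split $\ee S^\lambda$ into summands, indexed by families of partitions $(\lambda^C)$ with $\lambda$ at the root. The strands of a cluster travel together, and those of a block travel in parallel. Hence $G_\beta$ commutes with $\ee$, and permutes the summands as the monodromy permutes the clusters. Only invariant families contribute to the trace. By \eqref{twists}, on such a summand we have $(q^{-\kappa}G_\beta)^N=1$, where
$$\kappa=\sum_C\sigma_C\Big(\ct(\lambda^C)-\sum_{C'}\ct(\lambda^{C'})\Big).$$
So the trace of $q^{-\kappa}G_\beta$ on this summand takes finitely many values. It is continuous in $v>0$, and thus equal to its value at $v=1$.

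At $v=1$, Schur--Weyl duality identifies the summand with $\bigotimes_C\Hom(V_{\lambda^C},\bigotimes_{C'}V_{\lambda^{C'}})$, where the $V_\nu$ are the polynomial representations of a large general linear group. For a leaf, the blocks take the place of the children. The braid acts by permuting factors. The $r_C$ factors in the orbit of $C$ are permuted cyclically, so they contribute the trace of $\beta^{r_C}$ on one of them. Now $\beta^{r_C}$ permutes the children of $C$ in cycles of length $r_{C'}/r_C$. This trace is therefore $\langle s_{\lambda^C},\prod_{C'}p_{r_{C'}/r_C}[s_{\lambda^{C'}}]\rangle$, with one $C'$ from each orbit. For a leaf, it is $\langle s_{\lambda^C},Y_C\rangle$. Multiplying by $q^\kappa$ and summing over the invariant families gives the recursion for $Y_a$.
\end{proof}

We can now define the series which governs all our counts:
\begin{equation}\label{Omega}
\Omega(q,T):=\sum_{\lambda,\vec\lambda}\frac{H_\lambda(q)^{2g-2+k}}{\prod_jH_{\lambda^j}(q)}\prod_{a\in D}\langle Y_a(\vec\lambda),s_\lambda\rangle\,T^{(|\lambda^j|)_j},\qquad
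\HH_x(q):=(q-1)^2\,[T^x]\Log\Omega.
\end{equation}
A non-zero term has $(|\lambda^j|)_j\in P$, of rank $|\lambda|$. The series does not depend on the $\xi_j$.

\begin{lem}\label{symmetry}
The coefficients of $\Omega$ lie in $\Q(q)$, and $\Omega(q^{-1},T)=\Omega(q,T)$.
\end{lem}

\begin{proof}
By Proposition \ref{trace}, the coefficients lie in $\Q(v)$. The elements $-G_i$ satisfy the quadratic relation for the parameter $-v$, and also for $v^{-1}$. In the first case the labels of the simple modules are kept, and in the second they are transposed. Under either substitution, $H_\lambda$ is multiplied by $(-1)^{|\lambda|}$ and the trace by $(-1)^{\irr_a(x,x)}$. The total sign on a term of degree $x$ is $(-1)^{2Q(x)}=1$.
\end{proof}

\begin{exmp}
Take one point, with the single circle of $z^{-s/r}$, where $\gcd(r,s)=1$, and with $w_I=1$. Then $Y_a(\nu)=q^{-s\ct(\nu)}\tau^{s/r}p_r[s_\nu]$. For $g=0$ and $(r,s)=(2,5)$, we get $Y_a((1))=v^5s_{(2)}-v^{-5}s_{(1,1)}$. This gives $\HH_1=q^2+1$, the number of points of the cubic surface of the first Painlev\'e equation.
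\end{exmp}

\subsection{The number of flagged Stokes local systems}
Let the $\xi_j$ now be elements of $\F_q^\times$. A \emph{flagged} Stokes local system is a Stokes local system $L$ over $\F_q$ together with flags $L_I=W_{I,0}\supseteq\dots\supseteq W_{I,w_I}=0$ such that $(h_I-\xi_{I,t})W_{I,t-1}\subseteq W_{I,t}$. Its \emph{class} $x\in P$ is given by $x_{I,t}=\dim W_{I,t-1}-\dim W_{I,t}$. For an object $M$ of class $[M]$, we set
$$\wt(M):=q^{-Q([M])}/|\Aut M|.$$
Let $Z^{\rm fl}:=\sum_M\wt(M)T^{[M]}$, the sum being over the isomorphism classes of flagged objects.

\begin{thm}\label{count}
We have
$$Z^{\rm fl}=\Exp\Big(\frac1{q-1}\sum_{x\in P,\ \xi^x=1}\HH_x(q)\,T^x\Big).$$
\end{thm}

\begin{proof}
Fix $x\in P$ of rank $n$, and set $G:=\GL_n(\F_q)$. For $u\in G$, let $N_a(u)$ be the number of ways to equip the local system on $\partial_a$ with monodromy $u$ with Stokes filtrations and flags of class $x$. Then $q^{Q(x)}[T^x]Z^{\rm fl}=|G|^{-1}\sum\prod_aN_a(u_a)$. The sum is over all homomorphisms $\pi_1(\widehat X)\to G$, and the $u_a$ are the boundary monodromies.

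Refine the Stokes filtrations by the flags. We obtain a sequence $F_0,\dots,F_l$ of filtrations of $\F_q^n$ indexed by the blocks. Consecutive filtrations have a common splitting, and $uF_l=F_0$. Any such sequence defines a monodromy $h_j$ on the graded piece $j$ around its circle, and $N_a(u)$ counts the sequences for which $h_j=\xi_j$ for all $j\in J_a$.

Choose irreducible representations $\psi_j$ of $\GL_{x_j}(\F_q)$. Let $\Psi_a$ be their product under $\circ$, with one factor $\psi_j$ for each block $(\phi,j)$. The Stokes braid, with each block regarded as one strand, defines an endomorphism $\cc_a$ of $\Psi_a$. The operator of a positive permutation braid is the sum over the filtrations having a common splitting with a given one. Moreover, the $r_j$ factors $\psi_j$ are permuted cyclically. Hence
$$\Tr(u\,\cc_a,\Psi_a)=\sum_{F_0,\dots,F_l}\ \prod_{j\in J_a}\psi_j(h_j).$$
The characteristic function of the scalar $\xi_j$ is $\sum_\psi\psi(1)\omega_\psi(\xi_j)^{-1}\psi/|\GL_{x_j}(\F_q)|$. Frobenius' formula for surface groups now gives
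\begin{equation}\label{frob}
q^{Q(x)}[T^x]Z^{\rm fl}=\sum_{\chi,(\psi_j)}\Big(\frac{|G|}{\chi(1)}\Big)^{2g-2+k}\prod_j\frac{\psi_j(1)\,\omega_{\psi_j}(\xi_j)^{-1}}{|\GL_{x_j}(\F_q)|}\prod_a\Tr\big(\cc_a,\Hom_G(\chi,\Psi_a)\big).
\end{equation}

Let $(\lambda_\gamma)$ and $(\lambda^j_\gamma)$ be the labels of $\chi$ and $\psi_j$, and set $x^\gamma:=(|\lambda^j_\gamma|)_j$. Each $\psi_j$ is cut out of a product of cuspidals by Hecke idempotents. By naturality of the braiding, $\cc_a$ is the restriction of the operator of a cabled braid, coloured by cuspidals. The part of colour $\gamma$ of this braid is $\beta_a(x^\gamma)$. Theorem \ref{iso} and Proposition \ref{trace} yield
$$\Tr\big(\cc_a,\Hom_G(\chi,\Psi_a)\big)=q^{\irr_a(x,x)/2}\prod_\gamma\omega_\gamma(-1)^{\irr_a(x^\gamma,x^\gamma)}\,\langle Y_a(\vec\lambda_\gamma),s_{\lambda_\gamma}\rangle\big|_{q\mapsto q^{|\gamma|}}.$$
Insert this and Theorem \ref{classical}(e) into \eqref{frob}. The explicit powers of $q$ multiply to $q^{Q(x)}$. By \eqref{parity}, the signs and central characters multiply to $\prod_\gamma\omega_\gamma(\xi^{x^\gamma})^{-1}$. Thus $Z^{\rm fl}$ is the product over all $\gamma$ of the series obtained from $\Omega(q^{|\gamma|},T)$ by substituting $T^x\mapsto\omega_\gamma(\xi^x)^{-1}T^{|\gamma|x}$. Taking logarithms,
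$$\log Z^{\rm fl}=\sum_{N\geq1}\sum_x\frac{\HH_x(q^N)\,T^{Nx}}{N(q^N-1)^2}\sum_{|\gamma|\text{ divides }N}|\gamma|\,\omega_\gamma(\xi^x)^{-N/|\gamma|}.$$
By Theorem \ref{classical}(b), the inner sum is the sum of $\theta(\xi^x)^{-1}$ over all characters $\theta$ of $\F_{q^N}^\times$. It equals $q^N-1$ if $\xi^x=1$, and $0$ otherwise.
\end{proof}

\section{An inversion theorem and the $E$-polynomial of $\cM(\bV)$}

Theorem \ref{count} counts all objects, whereas the points of $\cM(\bV)$ are the semisimple ones. To pass from one number to the other, we first embed the flagged objects in an abelian category. For this we use the chains of linear maps of Crawley-Boevey and Shaw \cite{CS}.

\subsection{The category $\cA$}
An object of $\cA$ consists of a Stokes local system $L$ and, for each circle $I$, of vector spaces $W_0=L_I,W_1,\dots,W_w=0$ with maps $\pi_t:W_{t-1}\to W_t$ and $\iota_t:W_t\to W_{t-1}$. We omit $I$ from the notation. Setting $h_0:=h_I$ and $h_t:=\xi_t+\pi_t\iota_t$, we require that
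\begin{equation}\label{legs}
h_{t-1}=\xi_t+\iota_t\pi_t\qquad(1\leq t\leq w).
\end{equation}
The $h_t$ are then invertible, and commute with the maps $\iota$ and $\pi$. The class of an object is defined as before. It lies in the monoid
$$\Lambda^+:=\{x\in\Lambda\mid\textstyle\sum_{s>t}x_{I,s}\geq0\text{ for all }I\text{ and all }t\geq0\}.$$
The flagged objects are those for which every $\iota_t$ is injective. If each $h_I$ is killed by $\prod_t(h_I-\xi_{I,t})$, we write $L^\circ$ for the flagged object with $W_t=\operatorname{im}\prod_{s\leq t}(h_I-\xi_s)$. Let $\epsilon_j$ be the standard basis of $\Z^J$, and set
$$\Phi:=\{\epsilon_{I,t'}-\epsilon_{I,t}\mid t<t',\ \xi_{I,t}=\xi_{I,t'}\}.$$

\begin{lem}\label{simples}
\begin{enumerate}
\item[(a)] Every object has a largest subobject of rank $0$, and the quotient is flagged.
\item[(b)] The simple objects of rank $0$ are one-dimensional, one for each class $\epsilon_{I,t+1}-\epsilon_{I,t}$ in $\Phi$. The other simple objects are the $L^\circ$ with $L$ irreducible.
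\item[(c)] The simple objects of class $d$ correspond to the irreducible $L$ with $h_I\in\mathcal C_I$. The semisimple objects of class $d$ correspond to the semisimple $L$ with $h_I\in\overline{\mathcal C}_I$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The kernels of the maps $\iota_1\cdots\iota_t$ form the required subobject.

(b) In rank $0$, the relations show that $h_t$ is killed by both $\prod_{s\leq t}(h_t-\xi_s)$ and $\prod_{s>t}(h_t-\xi_s)$. So $W_t=0$ unless $\xi_t=\xi_{t+1}$. What remains is a module over a product of preprojective algebras of type $A$, whose simple modules are one-dimensional. In positive rank, a simple object has every $\iota_t$ injective by (a). It has every $\pi_t$ surjective, since the spaces $\pi_t\cdots\pi_1L_I$ form a subobject. So it is of the form $L^\circ$, and $L^\circ$ is simple exactly when $L$ is irreducible.

(c) The first claim follows from \eqref{ranks}. A semisimple object is the sum of some $L^\circ$, with $L$ semisimple, and of simple objects of rank $0$. The multiplicities of the latter are determined by $L$ and the class. So $L$ occurs if and only if $\operatorname{rank}\prod_{s\leq t}(h_I-\xi_s)\leq\sum_{s>t}d_{I,s}$ for all $I$ and $t$, with equality for $t=0$ and whenever $\xi_t\neq\xi_{t+1}$. These are the usual rank conditions for $h_I\in\overline{\mathcal C}_I$.
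\end{proof}

\subsection{Extensions in $\cA$}

\begin{prop}\label{CY}
For all objects $M,N$ of $\cA$, we have
\begin{equation}\label{ext}
\dim\Ext^1(M,N)=\dim\Hom(M,N)+\dim\Hom(N,M)+([M],[N]).
\end{equation}
\end{prop}

\begin{proof}
Let $\cF$ be the sheaf on $\widehat X$ of local morphisms from the Stokes local system $L_M$ to $L_N$. Let $\cF^-$ be the subsheaf of those which vanish on the graded pieces. Near the boundary, $\cF$ is a direct sum over pairs $(\phi,\phi')$. The summand for $(\phi,\phi')$ is constant on the interior and on the open part of the boundary where $\phi'\leq\phi$, and is zero elsewhere. The sheaf $\cF^-$ has the same description with $\phi'<\phi$. Each open arc has compactly supported Euler characteristic $-1$, so
$$-\chi(\cF)=(2g-2+k)\rk M\rk N+\textstyle\sum_a\irr_a([M],[N]).$$
Verdier duality replaces the open part of the boundary in each summand by the interior of its complement. The trace pairing therefore identifies $H^2(\cF^-)^*$ with $\Hom(L_N,L_M)$. It identifies $H^2(\cF)^*$ with the space of morphisms $L_N\to L_M$ that vanish on the graded pieces, which is zero.

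Write $M_t,N_t$ for the spaces $W_t$ of $M$ and $N$. Let $\cF'\subseteq\cF$ be the kernel of evaluation into $\bigoplus_I\Hom(M_0,N_0)$ at the base points of the circles. Extensions of Stokes local systems are locally split. So $\mathcal E:=H^1(\cF')$ classifies the extensions of $L_M$ by $L_N$ equipped with a linear splitting of each fibre $L_I$. Since $H^0(\cF')=H^2(\cF')=0$, we have
$$\dim\mathcal E=-\chi(\cF)+\textstyle\sum_I\dim M_0\dim N_0.$$
The quotient $\cF'/\cF^-$ is a local system on the circles with their base points removed, extended by zero. This gives an exact sequence
$$\mathcal E\longrightarrow\textstyle\bigoplus_I\Hom(M_0,N_0)\longrightarrow H^2(\cF^-)\longrightarrow0.$$
The first map is the off-diagonal block of $h_I$, up to sign and multiplication by $h_I^{-1}$. The transpose of the second map sends $f\in\Hom(L_N,L_M)$ to its components $f_I$.

Now form a complex $C^0\to C^1\to C^2$, with
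$$C^0=C^2=\bigoplus_{I,\,0\leq t<w}\Hom(M_t,N_t),\qquad
C^1=\mathcal E\oplus\bigoplus_{I,\,0<t<w}\big(\Hom(M_{t-1},N_t)\oplus\Hom(M_t,N_{t-1})\big).$$
An element of $C^1$ defines an extension of Stokes local systems, and triangular maps $\pi_t,\iota_t$ on the spaces $N_t\oplus M_t$. The second differential is the off-diagonal block of the relations \eqref{legs}. The first one changes the splittings. Thus $H^0=\Hom(M,N)$ and $H^1=\Ext^1(M,N)$.

By the trace pairing, an element of $(C^2)^*$ is a family of maps $\theta_t:N_t\to M_t$. It kills the image of the second summand of $C^1$ exactly when it commutes with all $\iota_t$ and $\pi_t$. By the exact sequence above, it kills the image of $\mathcal E$ exactly when $(h_0\theta_0)_I$ comes from a morphism $L_N\to L_M$. So $\theta\mapsto(h_t\theta_t)$ identifies $(H^2)^*$ with $\Hom(N,M)$. Finally,
$$\dim C^1-2\dim C^0=-\chi(\cF)-\sum_{I,t}(\dim M_{t-1}-\dim M_t)(\dim N_{t-1}-\dim N_t)=([M],[N]).\qedhere$$
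\end{proof}

\subsection{From all objects to simple objects}
In this subsection, we consider any $\F_q$-linear abelian category with finite $\Hom$ spaces. We suppose given a class $M\mapsto[M]$, additive on exact sequences, with values in an abelian group. This group carries an even symmetric bilinear form for which \eqref{ext} holds. We assume that every element is the class of finitely many objects, and is a sum of classes of non-zero objects in finitely many ways. The category $\cA$ has these properties.

For a simple object $S$, set $q_S:=|\End S|$. We define
$$Z:=\sum_M\wt(M)T^{[M]},\qquad R=\sum_xR_xT^x:=\prod_{S\text{ simple}}\ \sum_{m\geq0}\frac{T^{m[S]}}{(q_S)_m}.$$
By Riedtmann's formula, the number of injections $A\to M$ with cokernel isomorphic to $B$, divided by $|\Aut M|$ and summed over $M$, is $|\Ext^1(B,A)|/(|\Hom(B,A)||\Aut B|)$. Together with \eqref{ext}, this gives
\begin{equation}\label{hall}
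\sum_M\wt(M)\,\#\{A\hookrightarrow M\text{ with cokernel}\cong B\}=q^{-Q([A])}\,\wt(B)\,|\Hom(A,B)|.
\end{equation}

\begin{thm}\label{inversion}
We have
$$\frac1Z=\sum_{x_1,x_2,\dots}\ \prod_{i\geq1}q^{-Q(x_i+x_{i+1}+\cdots)}\,R_{x_i}\,T^{ix_i},$$
where the sum is over the sequences of classes which are eventually zero.
\end{thm}

\begin{proof}
For a semisimple object $A$, set $F(A):=\sum_M\wt(M)\,\#\{A\hookrightarrow M\}\,T^{[M]}$. Thus $F(0)=Z$. Sum \eqref{hall} over $B$, and classify the maps $A\to B$ by their kernels. We obtain
$$F(A)=q^{-Q([A])}T^{[A]}\sum_{A'\subseteq A}F(A/A').$$
We substitute this identity into itself repeatedly. The process converges by our finiteness assumption, and gives
\begin{equation}\label{chains}
F(A_1)=Z\sum_{A_1\twoheadrightarrow A_2\twoheadrightarrow\cdots}\ \prod_{i\geq1}q^{-Q([A_i])}T^{[A_i]},
\end{equation}
where the sum is over the chains of quotients of $A_1$ which are eventually zero.

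For $A=\bigoplus S^{m_S}$, set $\mu(A):=\prod_S(-1)^{m_S}q_S^{m_S(m_S-1)/2}$. By the $q$-binomial theorem, the sum of $\mu(A)$ over all subobjects $A$ of the socle of $M$ is $0$, unless $M=0$. Hence
$$1=\sum_A\frac{\mu(A)}{|\Aut A|}F(A),\qquad\text{and}\qquad\frac{\mu(A)}{|\Aut A|}=\prod_S\frac1{(q_S)_{m_S}}.$$
Now insert \eqref{chains}. Consider the chains in which $\ker(A_i\to A_{i+1})$ is isomorphic to $\bigoplus S^{m_{S,i}}$ for each $i$. Their number is the product of Gaussian multinomial coefficients $\prod_S\big((q_S)_{m_S}/\prod_i(q_S)_{m_{S,i}}\big)$. The numerators cancel. If $x_i$ is the class of the $i$-th kernel, then $[A_i]=x_i+x_{i+1}+\cdots$. Summing over the kernels with given classes produces $\prod_iR_{x_i}$.
\end{proof}

\begin{rem}
The use of the M\"obius function of the socle is Reineke's idea \cite{Re}, which was applied to free groups in \cite{MR}. In those categories, the term $\Hom(N,M)$ in \eqref{ext} is absent, and no chains appear. For nilpotent modules over the preprojective algebra of a quiver without loops, Theorem \ref{inversion} recovers a formula of Bozec, Schiffmann and Vasserot \cite{BSV}, by way of Hua's formula.
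\end{rem}

\begin{cor}\label{total}
For the category $\cA$, we have $Z=Z^{\rm fl}\cdot\Exp\big(\frac q{q-1}\sum_{\alpha\in\Phi}T^\alpha\big)$.
\end{cor}

\begin{proof}
Let $Z_0$ be the series of the subcategory of objects of rank $0$. There are no non-zero maps from such an object to a flagged one. So Lemma \ref{simples}(a) and \eqref{hall} give $Z=Z_0Z^{\rm fl}$.

By Lemma \ref{simples}(b), the simple objects of rank $0$ are the vertices of a union of quivers of type $A$, with Tits form $-Q$ and positive roots $\Phi$. Hua's formula \cite{Hu} for this quiver states that
$$\sum_{m_1\geq m_2\geq\cdots}\ \prod_i\frac{q^{Q(m_i)}T^{m_i}}{\prod_S(q^{-1})_{(m_i-m_{i+1})_S}}=\Exp\Big(\frac1{q-1}\sum_{\alpha\in\Phi}T^\alpha\Big),$$
where the $m_i$ are dimension vectors. After replacing $q$ by $q^{-1}$, the left-hand side is $1/Z_0$, by Theorem \ref{inversion}.
\end{proof}

\subsection{The $E$-polynomial of $\cM(\bV)$}
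We return to a formal type $\bV$ over $\C$, with class $d$, and to an indeterminate $q$. We define rational functions $\irrn_x(q)$, for $0\neq x\in\Lambda^+$, by the equations
\begin{gather}
\sum_xR_xT^x=\Exp\Big(\frac1{1-q}\sum_x\irrn_x(q)T^x\Big),\label{eq1}\\
\sum_{x_1,x_2,\dots\in\Lambda^+}\ \prod_{i\geq1}q^{-Q(x_i+x_{i+1}+\cdots)}R_{x_i}T^{ix_i}
=\Exp\Big(\frac1{1-q}\Big(\sum_{x\in P,\ \xi^x=1}\HH_x(q)T^x+q\sum_{\alpha\in\Phi}T^\alpha\Big)\Big).\label{eq2}
\end{gather}
Write $y\leq x$ if $x-y\in\Lambda^+$. The coefficient of $T^x$ on the left of \eqref{eq2} is $q^{-Q(x)}R_x$ plus a polynomial in the $R_y$ with $y<x$. So each $\irrn_x$ is determined in finitely many steps by the explicit series \eqref{Omega}.

We say that a complex variety has \emph{polynomial count} $p(q)$ if it has a model over a finitely generated ring $\mathcal O\subset\C$ with $p(q)$ points over $\F_q$, for every homomorphism $\mathcal O\to\F_q$. By Katz's theorem \cite[Appendix]{HR}, its $E$-polynomial is then $p$, evaluated at the product of the two Hodge variables. In this case we write $E=p(q)$. We can now prove our main result.

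\begin{thm}\label{main}
For every genus $g$ and every formal type $\bV$, the varieties $\cM^{\rm irr}(\bV)$ and $\cM(\bV)$ have polynomial count, and
$$E(\cM^{\rm irr}(\bV))=\irrn_d(q),\qquad E(\cM(\bV))=[T^d]\Exp\Big(\sum_x\irrn_x(q)T^x\Big).$$
\end{thm}

\begin{proof}
Let $\mathcal O$ be generated by the $\xi_j^{\pm1}$, and by the inverses of the non-zero elements among the $\xi_j-\xi_{j'}$ and the $\xi^x-1$ with $x\in P$ and $x\leq d$. Every homomorphism $\mathcal O\to\F_q$ preserves the set $\Phi$ and the conditions $\xi^x=1$ in this range.

Let $a_x(\F_q)$ be the number of absolutely simple objects of class $x$ over $\F_q$. A simple object $S$ with $q_S=q^e$ corresponds to a Frobenius orbit of $e$ absolutely simple objects over $\F_{q^e}$, each of class $[S]/e$. Using Euler's identity, we obtain
\begin{equation}\label{logs}
\log R=\sum_{N,x}\frac{a_x(\F_{q^N})}{N(1-q^N)}T^{Nx},\qquad
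\log\prod_S\frac1{1-T^{[S]}}=\sum_{N,x}\frac{a_x(\F_{q^N})}NT^{Nx}.
\end{equation}
By Theorems \ref{count} and \ref{inversion} and Corollary \ref{total}, the series $R$ satisfies \eqref{eq2} in all degrees $x\leq d$. By induction on $x$, simultaneously for all finite fields over $\mathcal O$, it follows that $a_x(\F_q)=\irrn_x(q)$ for $x\leq d$. A rational function with integer values at infinitely many integers is a polynomial, so these $\irrn_x$ are polynomials. By the second identity in \eqref{logs}, the number of semisimple objects of class $d$ is $[T^d]\Exp(\sum\irrn_xT^x)$.

Form the variety of Stokes matrices over $\mathcal O$, with the closures $\overline{\mathcal C}_I$ defined by rank conditions. By Seshadri's theorem \cite{Se}, its affine quotient is a model of $\cM(\bV)$ whose geometric points are the closed orbits, that is, the semisimple Stokes local systems. Automorphism groups of modules are connected. So, by Lang's theorem, the $\F_q$-points of the quotient are the isomorphism classes of semisimple Stokes local systems over $\F_q$. The absolutely irreducible ones with the exact ranks \eqref{ranks} are the $\F_q$-points of the open subscheme $\cM^{\rm irr}(\bV)$. Lemma \ref{simples}(c) completes the proof.
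\end{proof}

We call $\bV$ \emph{generic} if every $\mathcal C_I$ is semisimple, $\xi^d=1$, and $\xi^x\neq1$ whenever $x$ and $d-x$ are non-zero elements of $P$.

\begin{cor}\label{generic}
If $\bV$ is generic, then $E(\cM(\bV))=q^{Q(d)}\HH_d(q)$. This polynomial satisfies the curious Poincar\'e duality $E(q)=q^{2Q(d)+2}E(q^{-1})$.
\end{cor}

\begin{proof}
The roots $\xi_{I,t}$ on each circle are distinct, so a flagged object of class $d$ is just a Stokes local system with $h_I\in\mathcal C_I$. A subobject of class $x$ has $\xi^x=1$, because $\xi^x$ is the product of the determinants of its boundary monodromies. So every object of class $d$ is absolutely irreducible, and has $q-1$ automorphisms. Theorem \ref{count} gives $[T^d]Z^{\rm fl}=\HH_d/(q-1)$, which proves the formula. The duality follows from Lemma \ref{symmetry}.
\end{proof}

\section{The $E$-polynomials of the character varieties of a closed surface}

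Let $\pi$ be the fundamental group of a closed surface of genus $g\geq1$, and write $\cM(G):=\Hom(\pi,G)/\!/G$. The representations of $\pi$ form the category $\cA$ for one point with $\Theta_a=\{0\}$, $w_I=1$ and $\xi=1$. Here $\Lambda=\Z$, $Q(n)=(g-1)n^2$ and $\Omega=\sum_\lambda H_\lambda^{2g-2}T^{|\lambda|}$. We treat $\GL_n$ and $\SL_n$ together, by keeping track of determinants.

\subsection{The $E$-polynomials of $\cM(\GL_n)$ and $\cM(\SL_n)$}
Let $\mu$ now be the M\"obius function. For $m,e\geq1$ and $u\mid m$, we set
\begin{gather*}
N^{(m)}_{e,u}(q):=\frac1{em}\sum_{f\mid e}\mu(e/f)\,(q^f-1)\,\#\{z\in\Z/m\Z\mid(e/f)z\text{ has order }u\},\\
Z^{(m)}:=\prod_{e\geq1}\prod_{u\mid m}\Big(\sum_\lambda H_\lambda(q^{eu})^{(2g-2)m/u}\,T^{em|\lambda|}\Big)^{N^{(m)}_{e,u}(q)}.
\end{gather*}
We define $R_n^{(m)}$ recursively, with $R_0^{(m)}=1$, by
\begin{equation}\label{eq3}
\sum_\lambda q^{(1-g)\sum_i\lambda_i^2}\prod_{i\geq1}R^{(m/\gcd(m,i))}_{\lambda_i-\lambda_{i+1}}\ T^{|\lambda|}=\frac1{Z^{(m)}}.
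\end{equation}
Finally, we set
$$\sum_n\irrn^{(m)}_nT^n:=(1-q)\Log\sum_nR^{(m)}_nT^n,\qquad\sum_nE^{(m)}_nT^n:=\Exp\sum_n\irrn^{(m)}_nT^n.$$
Let $\varphi_{2g}(m)$ be the number of elements of order $m$ in $(\Z/m\Z)^{2g}$.

\begin{thm}\label{closed}
For all $n$ and $g$, the varieties $\cM(\GL_n)$ and $\cM(\SL_n)$ have polynomial count, and
$$E(\cM(\GL_n))=E_n^{(1)},\qquad E(\cM(\SL_n))=\frac1{(q-1)^{2g}}\sum_{m\mid n}\varphi_{2g}(m)\,E_n^{(m)}.$$
\end{thm}

\begin{proof}
Set $\mathcal J:=\Hom(\pi,\F_q^\times)$, and let $\theta$ be a character of $\mathcal J$ of order $m$. Apply Theorem \ref{inversion} with the class $(\dim M,\det M)\in\Z\times\mathcal J$, and substitute $T^{(n,y)}\mapsto\theta(y)T^n$. We obtain series $Z^\theta$ and $R^\theta$. They satisfy \eqref{eq3}, with $Z^\theta$ on the right and with $R^{\theta^i}$ in the $i$-th factor on the left. Note that $\theta^i$ has order $m/\gcd(m,i)$.

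We claim that $Z^\theta=Z^{(m)}$. The automorphisms of $\pi$ induce all of $\mathrm{Sp}_{2g}(\Z)$ on homology, and so they permute the characters of order $m$ transitively. We may therefore assume that $\theta(y)=\theta_1(y(a_1))$, where $a_1$ is the first standard generator of $\pi$ and $\theta_1$ is a character of $\F_q^\times$ of order $m$. For $G=\GL_n(\F_q)$, the sum $\sum_{A,B}\theta_1(\det A)\chi([A,B])$ equals $|G|^2/\chi(1)$ if $\chi$ is invariant under twisting by $\theta_1\circ\det$, and $0$ otherwise. Hence Frobenius' formula and Theorem \ref{classical}(e) give
$$Z^\theta=\sum_{(\lambda_\gamma)}\prod_\gamma H_{\lambda_\gamma}(q^{|\gamma|})^{2g-2}\,T^{|\gamma||\lambda_\gamma|},$$
where the sum is over the labels that are constant on the orbits of twisting.

Identify the cuspidals with the Frobenius orbits in $\overline{\F}_q^\times$. Twisting then becomes multiplication by the $m$-th roots of unity. So an orbit of twisting is the set of $m$-th roots of the elements of one Frobenius orbit. Let this Frobenius orbit have size $e$ and contain $y$. The $e$-th power of Frobenius multiplies each $m$-th root of $y$ by $y^{(q^e-1)/m}$. If this element has order $u$, the orbit of twisting consists of $m/u$ cuspidals with $|\gamma|=eu$. For $f\mid e$ and $y\in\F_{q^f}^\times$, we have $y^{(q^e-1)/m}=(y^{(q^f-1)/m})^{e/f}$. By M\"obius inversion, the number of orbits with given $e$ and $u$ is $N^{(m)}_{e,u}(q)$. This proves the claim.

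The identities \eqref{logs} remain valid after the substitution. The number $a_n(\F_{q^N})$ is replaced by the sum of $\theta(\mathrm{Norm}\det S)$ over the absolutely irreducible representations $S$ of dimension $n$ over $\F_{q^N}$. The character $\theta\circ\mathrm{Norm}$ again has order $m$. By induction on $n$, this sum equals $\irrn^{(m)}_n(q^N)$. Consequently, the sum of $\theta(\det M)$ over the semisimple representations of dimension $n$ is $E^{(m)}_n(q)$. For $\theta=1$, this is the number of $\F_q$-points of $\cM(\GL_n)$.

The $\F_q$-points of $\cM(\SL_n)$ are the semisimple representations with trivial determinant. Their number is the average of the above sums over the $(q-1)^{2g}$ characters $\theta$. Tensoring with $y\in\mathcal J$ multiplies the sum for $\theta$ by $\theta(y)^n$, so only the characters with $\theta^n=1$ contribute. If $q\equiv1\pmod n$, there are $\varphi_{2g}(m)$ of them of order $m$, for each $m\mid n$. We conclude as in Theorem \ref{main}, with $\mathcal O=\Z[e^{2\pi i/n},1/n]$.
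\end{proof}

\begin{exmp}
Write $c:=2g-2$. For $n=2$, we find
\begin{align*}
E_2^{(1)}/(q-1)^{2g}&=(q^3-q)^c+(q^2-1)^c-q^c+\tfrac12q^{c+1}\big((q+1)^c-(q-1)^c\big)\\
&\qquad+\tfrac12q\big((q+1)^{c+1}+(q-1)^{c+1}\big),\\
E_2^{(2)}/(q-1)^{2g}&=\tfrac12q^c\big((q+1)^c+(q-1)^c-2\big).
\end{align*}
These agree with \cite{MM,BH}. For instance, $E(\cM(\SL_2))=q^6+17q^4+q^2+1$ in genus $2$. For $\GL_4$, the first new case, equation \eqref{eq3} reads
$$q^{-8c}R_4+q^{-5c}R_1R_2+q^{-4c}R_2+q^{-3c}R_1^2+q^{-2c}R_1=[T^4]\,\big(1/Z^{(1)}\big),$$
where $R_i=R_i^{(1)}$.
\end{exmp}

\subsection{The Euler characteristic for $\PGL_n$}
Let $\overline\cM_n$ be the quotient of $\cM(\SL_n)$ by the group of characters of $\pi$ of order dividing $n$. This is the component of $\cM(\PGL_n)$ which contains the trivial representation. The variety $\cM(\GL_n)$ is the quotient of $\cM(\SL_n)\times(\C^\times)^{2g}$ by the same group, which acts trivially on the cohomology of the torus. Hence $E(\overline\cM_n)=E_n^{(1)}/(q-1)^{2g}$.

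\begin{cor}\label{euler}
For $g\geq2$, the Euler characteristics of the varieties $\overline\cM_n$ are given by
$$\sum_{n\geq1}\frac{\chi(\overline\cM_n)}{n^s}=\frac{\zeta(s-2g+1)}{\zeta(s)\,\zeta(s-2g+3)}.$$
\end{cor}

\begin{proof}
Set $\eta:=q-1$. The function $H_\lambda^{2g-2}$ vanishes to order $(2g-2)|\lambda|$ at $\eta=0$. So only $\lambda=(1)$ contributes to the leading term of $\Log\Omega$, and $\HH_n=\mu(n)n^{2g-3}\eta^{2g}+O(\eta^{2g+1})$, as in \cite{HR}. By induction, \eqref{eq1} and \eqref{eq2} show that $R_n=O(\eta^{2g-1})$ for $n\geq1$, and that $\irrn_n=\alpha_n\eta^{2g}+O(\eta^{2g+1})$ for some numbers $\alpha_n$.

Modulo $\eta^{2g}$, all products of two of the $R_n$ vanish, and the coefficient of $T^n$ on the left of \eqref{eq2} becomes $\sum_{i\mid n}R_{n/i}$. Write $A(s):=\sum\alpha_nn^{-s}$. Comparing the coefficients of $\eta^{2g-1}$ in \eqref{eq2}, we get
$$\zeta(s)\,\zeta(s-2g+2)\,A(s)=\zeta(s-2g+2)/\zeta(s-2g+3).$$
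Finally, the coefficient of $\eta^{2g}$ in $[T^n]\Exp(\sum\irrn_nT^n)$ is $\sum_{N\mid n}N^{2g-1}\alpha_{n/N}$. So the required series is $\zeta(s-2g+1)A(s)$.
\end{proof}

\end{document}
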